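\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\Ent{\mathbf{H}}
\newcommand\B{\mathcal{B}}
\newcommand\N{\mathcal{N}}
\newcommand\X{\mathcal{X}}
\newcommand\eps{\varepsilon}
\newcommand\tr{\operatorname{tr}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\diam{\operatorname{diam}}

\begin{document}

\title{A quasipolynomial Margulis lemma for approximate groups}
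\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that a symmetric set whose $R$-th power lies in a $K$-approximate group generates a virtually nilpotent group, provided that $R\geq\exp(C(\log\log K)^{64})$. It follows that the Margulis constant of $n$-manifolds with Ricci curvature at least $-(n-1)$ is at least $\exp(-C\log^{64}n)$. The proof also gives a quasipolynomial bound for the diameter of every finite simple group.
\end{abstract}

\maketitle

\section{Introduction}

The Margulis lemma asserts that in a discrete group of isometries of a manifold of bounded curvature, the elements which move a given point by a small enough amount generate a virtually nilpotent group. Kapovitch and Wilking \cite{kw}, following Cheeger and Colding, showed that a lower bound on the Ricci curvature is sufficient. Breuillard, Green and Tao \cite{bgt} found that this is really a fact about \emph{$K$-approximate groups}, that is, finite symmetric sets $A\ni1$ for which $A^2$ is covered by $K$ left translates of $A$. Their structure theorem provides a number $R(K)$ such that any symmetric set $S\ni 1$ with $S^{R(K)}\subseteq A$ generates a virtually nilpotent group. This statement contains both Gromov's theorem on polynomial growth and the generalized Margulis lemma which he had conjectured.

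No bound for $R(K)$ comes out of \cite{bgt}. In residually nilpotent groups one may take $R=\exp(K^{O(1)})$, by the dimension lemma of \cite{dim} and its extension by Tointon \cite{tointon}. The recent quasipolynomial forms of the structure theorem \cite{quant,convex} give $R=\exp((\log K)^{O(1)})$ in every group. Our main result gains a further exponential.

\begin{theorem}\label{main} There is an absolute constant $C$ with the following property. Let $A$ be a $K$-approximate subgroup of an arbitrary group, where $K\geq16$, and let $S$ be a symmetric set containing the identity. If $S^R\subseteq A$ for some
\[R\geq\exp\big(C(\log\log K)^{64}\big),\]
then $S$ generates a virtually nilpotent group.
\end{theorem}

Nothing is assumed about the size of $A$, or about the density of $S$ in $A$. Balls in a free group show that one needs $R\gg\log K$, so the bound is quasipolynomial in the best conceivable one. Already the special case $K=|A|$ improves the finitary Gromov theorem of Shalom and Tao \cite{st}. We do not reach $R=(\log K)^{O(1)}$, which would imply the weak form of Grigorchuk's gap conjecture, and we do not estimate the index of the nilpotent subgroup.

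\begin{corollary}\label{margulis} Let $X$ be a metric space in which each ball of radius $4$ is covered by $K\geq 16$ balls of radius $1$. Let $\Gamma$ act on $X$ by isometries, let $x\in X$, and suppose that only finitely many elements move $x$ by at most $4$. Then the elements moving $x$ by at most $\exp(-C(\log\log K)^{64})$ generate a virtually nilpotent group.

In particular, $\exp(-C\log^{64}n)$ is a Margulis constant for complete Riemannian manifolds of dimension $n\geq3$ with $\mathrm{Ric}\geq-(n-1)$.
\end{corollary}

\emph{Remark.} In the Riemannian case \cite{quant,convex} yield $\exp(-n^{O(1)})$. Even for hyperbolic space the best constant is $O(n^{-1/2})$, see \cite{bel}.

The proof passes through the following statement. Here $\diam(G)$ is the largest diameter of a connected Cayley graph of $G$.

\begin{theorem}\label{babai} Every nonabelian finite simple group $G$ satisfies $\diam(G)\leq\exp(C(\log\log|G|)^{53})$.
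\end{theorem}

For alternating groups a stronger bound is due to Helfgott and Seress \cite{hs}, and we use it. For classical groups of rank $n$ over $\mathbb F_q$, compare the bound $q^{O(n\log^2n)}$ of \cite{hmpq}. Both theorems depend on the classification of finite simple groups.

The argument of \cite{dim} combines a lemma of Gleason with the existence of an element with large centralizer, and ours has the same two ingredients. A variational construction gives a commutator estimate of Gleason type with constants polynomial in $\log K$. It embeds a large ball of a minimal counterexample, approximately, in an orthogonal group of small dimension. There is no central series to supply large centralizers, so we obtain them from the entropy of invariant tensors. They turn out to be counterexamples too, and this contradicts minimality.

Section \ref{facts} collects basic facts, and Section \ref{gleason} proves the commutator estimate. Section \ref{tame} treats groups which are close to soluble. The large centralizers are found in Section \ref{central}, and the main results are deduced in Section \ref{end}.

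\section{Basic facts}\label{facts}

Throughout, $d$ is a large integer, $L=\log d$, and $o(1)$ refers to $d\to\infty$. We omit integer parts. Sets called $S$, $Y$ or $A$ are finite, symmetric and contain $1$. We write $y^z=z^{-1}yz$, and $\gamma_m$ for the terms of the lower central series. A \emph{$\delta$-representation} on a set $Y$ is a map $\rho:Y\to U(D)$ with $\rho(1)=1$, $\rho(g^{-1})=\rho(g)^{-1}$, and $\|\rho(gh)-\rho(g)\rho(h)\|\leq\delta$ whenever $g,h,gh\in Y$. It is \emph{separated} if $\|\rho(g)-1\|>1/4$ for all $g\neq1$.

The first lemma goes back to Milnor; compare \cite[Lemma 3.1]{dim} and \cite{emst}.

\begin{lemma}\label{chain} Let $N$ be the normal closure in $\langle S\rangle$ of a set $X\subseteq S^r$. If $|S^{10d(r+d)}\cap N|\leq e^d|X|$, then $N$ is generated by the conjugates of $X$ by $S^{2d}$.
\end{lemma}

\begin{proof} Let $N_j$ be generated by the conjugates of $X$ by $S^j$. If $N_{j-1}=N_j$ then $N_j=N$. Otherwise pick one of these conjugates $g_j\notin N_{j-1}$ for each $j\leq2d$. The $2^{2d}$ sets $g_{2d}^{e_{2d}}\cdots g_1^{e_1}X$, $e_j\in\{0,1\}$, are then disjoint, which is impossible.
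\end{proof}

Suppose that $|S^{3dr}B|\leq e^d|B|$, and let $j(x)$ be the least $j$ with $x\in S^jB$. The \emph{tent} of scale $r$ around $B$ is $w(x)=(e^{-j(x)/r}-e^{-3d})_+$. It satisfies $\|sw-w\|_i\ll\|w\|_i/r$ for $s\in S$ and $i=1,2$.

Next comes the pigeonhole step of Croot and Sisask \cite{cs}. It is proved by taking a maximal disjoint family of diagonal translates $x\mathcal G$.

\begin{lemma}\label{sample} Let $\nu\leq1/M$ be a probability measure on a finite set $B$, and let $\mathcal G$ be a set of $m$-tuples from $B$ with $\nu^{\otimes m}(\mathcal G)\geq2^{-m-1}$. Every finite $X$ has a subset $X_0$ of size at most $(4|XB|/M)^m$ such that each $x\mathcal G$, $x\in X$, meets some $x_0\mathcal G$, $x_0\in X_0$.
\end{lemma}

We use two standard concentration inequalities \cite{tropp}, each valid with probability at least $0.9$. The mean of $m$ independent copies of a $D\times D$ matrix of norm at most $1$ is within $O(\sqrt{\log(2D)/m})$ of its expectation. If $v$ is a random unit vector with $\E vv^*=1/D$, the mean of $O(D\log2D)$ copies of $vv^*$ is within $1/100D$ of $1/D$.

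We also need the following facts about finite groups.
\begin{enumerate}
\item A nonabelian simple group with a nontrivial complex projective representation of degree $m$ is alternating of degree $O(m)$, or has order $\exp(O(\log^2m))$ \cite{ls}. This applies to simple sections of $\Sym(m)$, which embed in $\Sym(m)$. Outer automorphism groups of simple groups are soluble.
\item $\diam(\mathrm{Alt}(m))\leq\exp(O(\log^4m\log\log m))$ \cite{hs}.
\item A direct product $Q$ of nonabelian simple groups $T_i$ has $\diam(Q)\leq(\log|Q|)^{O(1)}\max\diam(T_i)$ \cite{dona}.
\item A soluble group $Q$ has derived length $O(\log\log3|Q|)$ \cite{glasby}.
\item A finite subgroup of $U(D)$ has an abelian normal subgroup of index $\exp(O(D^2\log2D))$ (Jordan's theorem with the classical bound).
\item If $H$ is a subgroup of a nonabelian simple group $G$, then $|H||C_G(H)|\leq|G|$ \cite{cd}.
\end{enumerate}

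\begin{lemma}\label{orbits} Let $F\leq U(D)$ be finite, $D\leq d$. There is an $F$-invariant random unit vector $v$ with $\E vv^*=1/D$ such that the line $\C v$ always has at most $\Lambda=\exp(O(L^3))$ images under $F$. Consequently $F$ is covered by $\exp(O(DL^3))$ sets of diameter $1/10$, and its nonabelian composition factors have diameter at most $\exp(L^7)$.
\end{lemma}

\begin{proof} We claim that an irreducible finite $F\leq U(m)$, $m\geq2$, has a reducible subgroup of index $\exp(O(\log^2m))$. If there is a nonscalar abelian normal subgroup, take the stabilizer of one of its weight spaces. Otherwise let $Z$ be the group of scalars in $F$, and let $N/Z$ be minimal normal in $F/Z$. If $N/Z$ is abelian, then the elements of $N\setminus Z$ have trace zero, so $|N/Z|\leq m^2$. If not, $N/Z=T^r$ with $T$ simple and $r\leq m^2$. By (1), some nontrivial element of $T$ (a $3$-cycle in the alternating case) has $\exp(O(\log^2m))$ images under $\Aut(T)$. In both cases a nonscalar element of $F$ has $\exp(O(\log^2m))$ conjugates, since conjugates have equal determinant. Its centralizer proves the claim.

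Pass to a constituent of dimension at most $m/2$ and repeat. This gives a line with a small orbit in each irreducible constituent of $\C^D$, and Schur's lemma gives $v$. Now choose a basis of such lines. The subgroup fixing all of them is abelian of index at most $\Lambda^D$, whence the covering. The action on the union of their orbits has abelian kernel, so the last assertion follows from (1), (2) and (5).
\end{proof}

The descent in the next proof is the one used in \cite{emst}. It matters that the bound is linear in $\Delta$.

\begin{lemma}\label{series} Let $N$ be normal in $M=\langle Y\rangle$, of index at most $\exp(d^{10})$. Suppose that the nonabelian composition factors of $M/N$ have diameter at most $\Delta$, and that $|Y^R|\leq\exp(d^{10})$ for $R=\Delta\exp(L^7)$. Then there is a normal series $M=M_0\geq\dots\geq M_\ell$ with $\ell\ll L^2$ and $N^{(\ell)}\leq M_\ell\leq N$. Each $M_i$ is generated by $Y^R\cap M_i$, and each nonabelian factor $M_i/M_{i+1}$ is covered by this set.
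\end{lemma}

\begin{proof} Build a normal series of $M/N$ from the bottom, taking alternately the soluble radical and the socle. If one of these socles has $r$ simple factors, then all nonabelian composition factors above it are sections of $\Sym(r)$. The next socle is itself such a section, so comparing powers of $2$ shows that it has at most $r/2$ factors. Thus there are $O(L)$ socles. By (1)--(3), the lowest has diameter at most $d^{O(1)}\Delta$ and the others at most $\exp(L^5)$. By (4) the soluble parts refine into $O(L^2)$ abelian factors.

Let $\widehat M_i$ be the preimages of the terms, numbered from the top. At an abelian factor put $M_{i+1}=[M_i,M_i]$. At a socle put $M_{i+1}=M_i\cap\widehat M_{i+1}$. Then $\widehat M_i/M_i$ is always soluble, so $M_i$ surjects onto the socle in the second case. The length of the generators is multiplied by $d^{O(1)}$ in the first case, by Lemma \ref{chain}. In the second it is multiplied by at most three times the diameter of the socle, by Schreier's lemma. Finally, $N\cap M_i$ changes only at the abelian steps.
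\end{proof}

\section{A commutator estimate of Gleason type}\label{gleason}

Gleason's commutator estimates \cite{gleason} underlie \cite{bgt}, where their constants are polynomial in $K$. We need a version with logarithmic constants. The bound on the dimension below adapts the use of entropy to control harmonic functions in \cite{bdky,ozawa}.

\begin{proposition}\label{rep} Let $C_0$ be a sufficiently large constant. Suppose that $|S^n|\leq e^h|S|$, where $n\geq d^{C_0}$ and $\log n\leq h\leq d$. Then there is an $n^{-1/4}$-representation $\rho:S^{n^{1/8}}\to O(D)$ with the following properties.
\begin{enumerate}
\item[(i)] $D\leq d^{O(1)}$, with exponent independent of $C_0$. If $\log n\geq L^3$, then $D\ll Lh/\log n$.
\item[(ii)] If $\|\rho-1\|\leq d^{-12}$ on a set $X$, then $|\gamma_m(\langle X\rangle)|\ll h|S^n|$ for some $m\ll\log(d|S^n|)$.
\end{enumerate}
\end{proposition}

\begin{proof} \emph{Step 1: an extremal vector.} Put $q=n^{1/4}$, and let $G=\langle S\rangle$ act on real $\ell^2(G)$ by left translation. Let $\mu$ be the tent of scale $q^2$ around $S$, normalized to be a probability measure. For a unit vector $\phi$ write
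\[\psi=\mu*\phi,\qquad f(x)=\langle x\psi,\psi\rangle,\qquad u(x)=(1-q(1-f(x)))_+,\]
and consider
\[\Phi(\phi)=\log\sum_xu(x)^q-\beta,\qquad\text{where }\beta=\|\phi\|_1^2/|S^n|.\]
The set $U=\{f>1/2\}$ has at most $2\|\phi\|_1^2$ elements. So $\Phi$ is bounded above, and it is upper semicontinuous. For the normalized tent of scale $n/3d$ we have $f\geq1-O(d^4q^{-4})$ on $S$, and hence $\Phi\geq\log|S|-2$.

Put $\eps=d^{-20}|S^n|^{-1}$. Ekeland's variational principle gives $\phi$ with $\Phi(\phi)\geq\log|S|-2$ and $\Phi(\phi')\leq\Phi(\phi)+\eps\|\phi'-\phi\|$ for all unit $\phi'$. For this $\phi$,
\[\beta\ll h,\qquad|U|\ll h|S^n|,\qquad\sum u^q\gg|S|.\]
Let $p$ be the probability measure proportional to $u^{q-1}$. All but $e^{-d^2/3}$ of its mass lies in the \emph{bulk} $\{1-f\leq d^2/q^2\}$. Put $\omega=\mu*p*\mu$ and $\xi=\omega*\phi$. Then $\langle\xi,\phi\rangle=1-O(d^2/q^2)$, and the gradient of $\log\sum u^q$ is $\lambda\xi$ for some $\lambda\geq2q^2$.

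Let $\eta$ be a symmetric probability measure and $\chi=\phi-\eta*\phi$. Since $\|\phi-s\chi\|_1\leq\|\phi\|_1$ for $0\leq s\leq1$, differentiating $\Phi$ along the normalization of $\phi-s\chi$ gives
\[\langle\phi-\xi,\chi\rangle\leq O(d^2/q^2)\langle\phi,\chi\rangle+\eps\|\chi\|/q^2.\]
Define the cocycle $b(y)=q(y\xi-\xi)$. The choices $\eta=\omega$ and $\eta=\frac12(\delta_y+\delta_{y^{-1}})$ yield
\begin{equation}\label{trap}\|\phi-\xi\|\ll d^2/q^2,\qquad q\|y\phi-\phi\|\ll\|b(y)\|+\eps\quad(y\in G).\end{equation}

Let $Z=S^{6dq^2}$. If $g\in S^{cq^2}$ with $c$ small, then $\|g\omega-\omega\|_1\leq1$. Hence, for any function $F\geq0$,
\begin{equation}\label{factor}\text{each $z\in Z^2$ is a product of $O(d)$ elements $x^{\pm1}$ with $F(x)\leq4\E_\omega F$.}\end{equation}
As $\E_\omega\|b\|^2\ll d^2$, we get $\|b\|\ll d^2$ on $Z^2$. It follows that $\|b\|\ll d^2$ off a set of $\omega$-measure $e^{-d^2/3}$, and that $\|b\|\ll\sqrt q$ on the support of $\omega$. By \eqref{trap}, $\|\E_\omega b\|\ll d^2/q$.

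Put $M(y)=\eps+\max_{z\in Z}\|b(y^z)\|$, and suppose that $M(y)\leq d^{-2}$. If $y'=y^z$ with $\mu(z)>0$, then \eqref{trap} gives $\|y'\psi-\psi\|\ll M(y)/q$. On the bulk, translation by $y'$ therefore changes $f$ by $O(dM(y)/q^2)$, and so $|y'p-p|\ll dM(y)p$. Off the bulk, $|y'p-p|$ has mass at most $e^{-d^2/5}M(y)$. Thus
\begin{equation}\label{smooth}\sum_x|y\omega-\omega|(x)F(x)\ll M(y)(d\,\E_\omega F+e^{-d})\qquad(0\leq F\leq e^d).\end{equation}

\emph{Step 2: a subspace of small dimension.} Let $X_t$ have law $\omega^{*t}$, where $1\leq t\leq2q^{1/10}$. Then $X_t\in U$, and $b(X_t)$ is a martingale up to a drift $O(td^2/q)$. In particular $\E\|b(X_t)\|^4\leq d^{O(1)}t^2$. The entropy $\Ent(X_t)$ is increasing and concave in $t$, and lies between $\log|S|-O(1)$ and $\log|U|$. Hence the numbers $\iota(t)=t(\Ent(X_{t+1})-\Ent(X_t))$ have sum $O(h)$ over dyadic $t$.

Let $A_t=t^{-1}\E\,b(X_t)b(X_t)^T$. Let $\kappa$ be a power of $2$ close to $d^{-C_1}$, where $C_1$ is a large constant and $C_0$ is large in terms of $C_1$. We claim that
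\begin{equation}\label{cr}\tr\big((A_t+\kappa)^{-1}A_s\big)\ll\iota(t)+1\qquad(1\leq s\leq\kappa^5t,\ t\leq q^{1/10}).\end{equation}
Let $\theta(x)$ be the $\ell^2$ distance between the square roots of $x\omega^{*t}$ and $\omega^{*(t+s)}$. Its square is at most the relative entropy, so
\[\E\,\theta(X_s)^2\leq\Ent(X_{t+s})-\Ent(X_t)\leq s\iota(t)/t.\]
Put $\zeta(x)=\theta(x)+(\|b(x)\|+\sqrt s)/\sqrt t$. When $\zeta(x)\leq1$, Cauchy--Schwarz and the fourth moment bound show that four operators agree up to $d^{O(1)}\zeta(x)t$ in norm: the second moments of $b$ under these two measures, $tA_t$, and $txA_tx^{-1}$.

The means of a function under the two measures differ by at most $\theta(x)$ times the sum of its two $L^2$ norms. Apply this to the functions $\langle b,v\rangle$. If $\zeta(x)\leq\kappa^{3/2}$ we obtain
\[\|(A_t+\kappa)^{-1/2}b(x)\|^2\ll t\theta(x)^2+1.\]
The event $\zeta(X_s)>\kappa^{3/2}$ has probability at most $d^{O(1)}\kappa^{-3}s/t$. The same displayed bound in fact holds as long as $\zeta(x)\leq\kappa^{5/4}$, and this fails with probability at most $d^{O(1)}\kappa^{5/2}$. By the fourth moment bound, that event contributes $O(s)$ to the expectation of the left side at $x=X_s$. This proves \eqref{cr}.

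Fix $t_0\in[q^{1/20},q^{1/15}]$. At most $d^{O(1)}/\kappa$ eigenvalues of $A_{t_0}$ exceed $2\kappa$. If $\log n\geq L^3$ we can do better. Put $t_j=t_0\kappa^{-5j}$ for $j\leq J$, where $J$ is a large multiple of $L$. By averaging, choose $t_0$ so that $\sum_j\iota(t_j)\ll Lh/\log n$. Let $a_1(t)\geq a_2(t)\geq\dots$ be the eigenvalues of $A_t$. By \eqref{cr} and von Neumann's trace inequality,
\[\sum_i\sum_{j=1}^J\frac{a_i(t_{j-1})}{a_i(t_j)+\kappa}\ll\frac{Lh}{\log n}.\]
For some $i\ll Lh/\log n$ all $J$ ratios are therefore at most $1/2$, and then $a_i(t_0)\leq2\kappa$.

The case $s=1$ above shows that $\E_\omega\|xA_{t_0}x^{-1}-A_{t_0}\|\leq q^{-1/50}$. The spectrum of $\bar A=\E_\omega\,xA_{t_0}x^{-1}$ has a gap of length at least $\kappa^3$ inside $[3\kappa,4\kappa]$. Let $P$ be the spectral projection above this gap. Its rank $D$ satisfies (i), and
\[\|[y,P]\|\ll\kappa^{-3}\|y\bar Ay^{-1}-\bar A\|,\qquad\E_\omega\|P^\perp b\|^2\ll\kappa d,\]
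where $[y,P]=yP-Py$. The second estimate follows from \eqref{cr} with $s=1$.

Put $E(y)=\|P^\perp b(y)\|+\|[y,P]\|$ and $\kappa_1=\kappa^{1/3}$. We have
\begin{align*}
b(y)&=\sum_x(y\omega-\omega)(x)\big(b(x)+O(d^2/q)\big),\\
y\bar Ay^{-1}-\bar A&=\sum_x(y\omega-\omega)(x)\big(xA_{t_0}x^{-1}-A_{t_0}\big).
\end{align*}
So \eqref{smooth}, and \eqref{factor} with the cocycle identity, give respectively
\begin{equation}\label{leak}E(y)\leq\kappa_1M(y)\quad\text{if }M(y)\leq d^{-2},\qquad E(z)\leq\kappa_1\quad(z\in Z^2).\end{equation}

\emph{Step 3: commutators.} The function $N(y)=\|b(y)\|+\|(y-1)P\|$ is symmetric and subadditive. Moreover
\begin{equation}\label{split}N(y)\leq\|Pb(y)\|+\|P(y-1)P\|+E(y).\end{equation}
We claim that
\begin{equation}\label{rel}E(y)\leq(N(y)+\eps)/10\qquad\text{if }N(y)\leq d^{-10}.\end{equation}
Suppose first that $N(y)\leq d^{-6}$ and $z\in Z$. The identity $b(y^z)=z^{-1}(b(y)+(y-1)b(z))$, used on $Z^2$, shows that $M(y^z)\leq d^{-2}$. Split $b(z)$ and $zP$ into their $P$ and $P^\perp$ parts, and use $Pz^{-1}(y-1)=P(y^z-1)z^{-1}$ on the latter. This gives
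\[\|Pb(y^z)\|+\|P(y^z-1)P\|\leq d^3N(y)+2\kappa_1N(y^z).\]
Hence $N(y^z)\leq2d^3N(y)+2\kappa_1M(y^z)$. For arbitrary $y$, the numbers $c_j=\max_{z\in Z^j}\min(N(y^z),d^{-6})$ thus satisfy
\[c_{j+1}\leq2d^3c_j+2\kappa_1(d^4c_{j+2}+\eps).\]
It follows that $\sup_j(8d^3)^{-j}c_j\ll c_0+\eps$. So $M(y)\ll d^3(N(y)+\eps)$ when $N(y)\leq d^{-10}$, and \eqref{leak} gives \eqref{rel}.

Now let $N(g),N(h)\leq d^{-11}$ and $c=g^{-1}h^{-1}gh$. We have
\[hg(c-1)=(g-1)(h-1)-(h-1)(g-1).\]
Multiply on the left by $P$, and apply both sides to $q\xi$ and to the range of $P$. We find that
\[\|Pb(c)\|+\|P(c-1)P\|\leq4N(g)N(h)+\|[hg,P]\|N(c).\]
By \eqref{split} and \eqref{rel} this yields the commutator estimate
\[N(c)\leq5N(g)N(h)+\eps/2.\]

Let $\rho(g)$ be the orthogonal polar part of $PgP$ on the range of $P$. For $g\in S^{\sqrt q}$ we have $\|g\omega-\omega\|_1\ll q^{-3/2}$, so $\|[g,P]\|\leq q^{-5/4}$ and $\|b(g)\|\ll q^{-1/2}$. Thus $\rho$ is a $q^{-1}$-representation, and $N\leq d^{-11}$ on the set $X$ of (ii). All left-normed commutators of weight at least $m=\log_2(1/\eps)$ in $X^{\pm1}$ then have $N\leq2\eps$. They generate $\gamma_m(\langle X\rangle)$. Any product of $|U|+1$ of them lies in $U$, so the group they generate lies in $U$.
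\end{proof}

\begin{definition} A nontrivial group $G=\langle S\rangle$ is \emph{$n$-rigid} if $|S^n|\leq e^d$ and no nontrivial element of $S^n$ lies in a normal subgroup $N$ with $|\gamma_{d^2}(N)|\leq d^2|S^n|$.
\end{definition}

This property persists when $n$ is decreased. It forces $S^n\neq G$, and so $|S^n|\geq n$.

\begin{corollary}\label{faithful} Let $G=\langle S\rangle$ be $re^W$-rigid, where $W\geq L^{10}$, and put $h=\log|S^{re^W}|$. There is a separated real $\exp(-L^9)$-representation on $S^r$ of dimension $O(Lh/W)$.
\end{corollary}

\begin{proof} Apply Proposition \ref{rep} to $S^r$ with $n=e^W$. Suppose that $1\neq g\in S^r$ and $\|\rho(g)-1\|=\eta\leq1/4$. The normal closure of $g$ is not abelian. By Lemma \ref{chain}, $g$ fails to commute with one of its conjugates by $S^{2d}$. Their commutator $c$ has $\|\rho(c)-1\|\leq2\eta^2+O(e^{-W/4})$. After $O(\log L)$ repetitions we reach a nontrivial element of $S^{rd^2}$ with $\eta\leq d^{-13}$. By Lemma \ref{chain} and Proposition \ref{rep}(ii), its normal closure violates rigidity.
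\end{proof}

\section{Approximate representations of tame groups}\label{tame}

\begin{lemma}\label{stable} Let $H=\langle Y\rangle$ have a normal series $H=H_0\geq\dots\geq H_\ell=1$ with $\ell\ll L^4$, in which each nonabelian factor $H_{i-1}/H_i$ is covered by $Y\cap H_{i-1}$. Let $\delta=\exp(-L^8)$, and let $\rho$ be a $\delta$-representation of dimension $D\leq d$ on $Y^R$, where $R\geq\delta^{-C\ell}$. Then $\rho(Y)$ lies within $d^{O(\ell)}\delta$ of a finite subgroup of $U(D)$.
\end{lemma}

\begin{proof} We work with unital $*$-subalgebras $\B\subseteq M_D(\C)$, and measure automorphisms by their norm as maps on $\B$. An automorphism near $1$ is $\Ad(e^{iX})$ with $X\in\B$ correspondingly small. The averaging argument of \cite{gkr,kazhdan} therefore applies. An approximate homomorphism from a finite group to $\Aut(\B)$ is close to a homomorphism, and two close homomorphisms are conjugate by an element close to $1$. The bounds are linear in the error.

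Call a compact group \emph{toral} if its identity component is soluble, and hence a torus. We show by induction on $i$ that if $\alpha:Y^R\to\Aut(\B)$ is an approximate homomorphism which is approximately trivial on $H_i\cap Y^R$, then $\alpha(Y)$ is close to a toral group. Each step multiplies the error by $d^{O(1)}$ and the radius by $\delta^{O(1)}$. The symbol $\approx$ denotes equality up to $d^{O(1)}$ times the current error. The case $i=0$ is trivial. The lemma follows from the case $i=\ell$, $\alpha=\Ad\rho$, because a toral Lie group has arbitrarily dense finite subgroups.

We make two observations.

(a) \emph{Suppose that every $\alpha(g)$ is $\approx$ an element normalizing a finite group $\N\leq\Aut(\B)$. Then we may replace $\alpha$ by these elements, restricted to the fixed algebra $\B^\N$.} Indeed, let the restrictions be close to a toral group. After small inner corrections from $\B^\N$, they lie in it. The elements of the normalizer of $\N$ which restrict into this group again form a toral group. This is because a derivation which commutes with $\N$ and kills $\B^\N$ is implemented by a central element of $\B^\N$.

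(b) \emph{Let $\X_1\subseteq\dots\subseteq\X_{d^6}$ be sets of automorphisms which commute pairwise up to $\approx$ and satisfy $x^e\approx1$, for a fixed $e\leq d$. Suppose that each $\alpha(g)$, $g\in Y^{R'}$, conjugates $\X_j$ approximately into $\X_{j+1}$. Then (a) applies on $Y^{R'}$, with a group $\N$ which approximately contains $\X_1$.} To see this, note that a product of $d^{O(1)}$ of these automorphisms still satisfies $x^e\approx1$. So it is either $\approx1$ or at distance at least $1/10d$ from $1$. Choose $x_1,x_2,\dots$ greedily, first from $\X_1$, then from $\X_2$, and so on, each far from all monomials in its predecessors. The monomials modulo $\approx$ form a finite abelian group, whose order at least doubles with each choice. By volume packing this order is at most $\exp(O(d^4L))$. Hence some $\X_{j+1}$ contributes nothing. At that stage every $\alpha(g)$ induces an automorphism of the finite group, and averaging produces $\N$.

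If $H_{i-1}/H_i$ is covered by $Y$, then $\alpha$ defines an approximate homomorphism on this finite group. Averaging and (a) complete the step.

Suppose instead that $H_{i-1}/H_i$ is abelian. The letter $n$ will denote elements of $H_{i-1}\cap Y^{R/100}$. Their images commute approximately. Treating the orbits of $\alpha(Y)$ on the simple summands of $\B$ separately, we may assume that $\B\cong M_k(\C)^m$, with a transitive action on the summands. The permutation groups generated by $\alpha(H_{i-1}\cap Y^{R/100+2j})$ are abelian, and two consecutive ones coincide for some $j\leq d^2$. That group is normal in a transitive group, so its exponent divides $m$. Thus $\alpha(n)^m=\Ad(u_n)$ is inner. On each summand the commutator of $u_n$ and $u_{n'}$ is approximately a scalar of determinant $1$. The unitaries $v_n=u_n^k$ therefore commute approximately, and $\Ad(v_n)=\alpha(n)^e$ with $e=mk\leq d$.

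Put $R'=R/d^7$. Let $\X_j$ consist of the involutions $\Ad(1-2\pi)$, where $\pi$ is a spectral projection on one summand of some $v_n$ with $n\in Y^{2jR'}$. We require $\pi$ to belong to an arc whose endpoints are at distance at least $(2-jd^{-6})d^{-3}$ from the spectrum on that summand. These sets satisfy (b). Each $v_n$ with $n\in Y^{2R'}$ is within $O(d^{-2})$ of a combination of the projections occurring in $\X_1$. So after applying (a) we have $\|\alpha(n)^e-1\|\leq1/10$ for such $n$.

An isometry $x$ with $\|x^j-1\|\leq1/2$ for all $j\leq J$ has $\|x-1\|\leq1/J$. Taking powers of $n$, we conclude that $\alpha(n)^e\approx1$ for $n\in Y^{\delta R'}$. Now put $R''=\delta R'/d^7$ and apply (b) and (a) again, with $\X_j=\alpha(H_{i-1}\cap Y^{2jR''})$. This makes $\alpha$ approximately trivial on $H_{i-1}\cap Y^{R''}$.
\end{proof}

\begin{definition} A group is \emph{$\Delta$-tame} if it has a soluble normal subgroup of derived length at most $L^4$ and index at most $\exp(d^{10})$, such that the nonabelian composition factors of the quotient have diameter at most $\Delta$. It is \emph{tame} if these three bounds can be replaced by $L^3$, $\exp(d^3)$ and $\exp(L^7)$.
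\end{definition}

\begin{proposition}\label{improve} Let $H=\langle Y\rangle$ be $\Delta$-tame, and suppose that $|Y^R|\leq e^d$ for $R=\Delta\exp(L^{13})$. Let $\rho$ be an $\exp(-L^8)$-representation on $Y^R$ of dimension $D\leq d$. Then $\rho(Y)$ lies within $\exp(-L^8/2)$ of a finite subgroup of $U(D)$. If $\rho$ is separated, then $H$ is tame.
\end{proposition}

\begin{proof} Continue the series of Lemma \ref{series} by the derived series of its last term, and apply Lemma \ref{stable} to $Y^{\Delta\exp(L^7)}$. This gives the finite group $F$.

Let $f_y\in F$ be close to $\rho(y)$, and let $F_0$ be the abelian normal subgroup from Jordan's theorem. Let $M\leq(F/F_0)\times H$ be generated by the pairs $(f_yF_0,y)$, $y\in Y$, and let $N=M\cap(1\times H)$. By Lemmas \ref{orbits} and \ref{series}, $N^{(\ell)}$ lies in a subgroup of $N$ generated by words of length at most $\exp(2L^7)$, for some $\ell\ll L^2$. The commutator of two such words is trivial in $F$. If $\rho$ is separated, it is therefore trivial in $H$. So $N$ is soluble of derived length $O(L^2)$, and $H/N$ is a section of $F/F_0$.
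\end{proof}

\section{Many elements with large centralizer}\label{central}

\begin{proposition}\label{key} Let $G=\langle S\rangle$ be $n_0$-rigid, where $n_0=\exp(L^{44})$. There is a set $\Omega\subseteq S^{n_0}$ with the following properties.
\begin{enumerate}
\item[(i)] For each $g\in\Omega$, some subset of $C_G(g)\cap S^{n_0}$ generates a group which is not tame.
\item[(ii)] Some $L^6$ elements of $\Omega$ generate a group which is not tame.
\end{enumerate}
\end{proposition}

We begin by choosing a scale. Let $W=L^{42}$. Since $\log|S^r|$ can double only $O(L)$ times, there is $r\leq n_0$ such that $\log|S^{re^{-2W}}|\geq h/2$, where $h=\log|S^r|\geq W$. Put $R=\exp(L^{14})$ and $u=2hL^{14}/W$. By Corollary \ref{faithful} and a second use of the pigeonhole principle, there is a ball $A$ with $A^R\subseteq S^{n_0}$, and a separated $\exp(-L^9)$-representation $\rho:A^R\to O(D)$, such that
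\begin{equation}\label{scale}|A^R|\leq e^u|A|,\qquad D\leq u,\qquad|A|\geq\exp(uL^{27}).\end{equation}

Put $a=uL^4$, and let $\Omega$ consist of those $g\in A^{\sqrt R}$ for which $|C_G(g)\cap A^2|\geq e^a$. Property (i) is immediate. If $C_G(g)\cap A^2$ generated a tame group, then Proposition \ref{improve} and Lemma \ref{orbits} would bound its size by $\exp(O(DL^3))$. The work lies in showing that $\Omega$ is large.

In the next lemma $\Ent$ denotes von Neumann entropy. We refer to \cite{wilde} for the standard inequalities used.

\begin{lemma}\label{shuffle} Let $\varrho$ be a permutation-invariant density matrix on $V^{\otimes n}$, where $\dim V\leq d$ and $n\geq L^{10}$. Let $\sigma$ be its marginal on one factor, and let $\bar\varrho$ be the average of $\varrho\otimes\varrho$ over all permutations of the $2n$ factors. If $\Ent(\bar\varrho)-2\Ent(\varrho)\leq n/L^{10}$, then $\Ent(\varrho)\geq n(\Ent(\sigma)-o(1))$.
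\end{lemma}

\begin{proof} Let $\varrho_k$ be the marginal on $k$ factors. The trace norm $\theta_k=\|\varrho_{k+1}-\varrho_k\otimes\sigma\|_1$ increases with $k$. Place one copy of $\varrho$ on a random set $J$ of $n$ factors, and another on the rest. Then $I=\Ent(\bar\varrho)-2\Ent(\varrho)$ is the mutual information between $J$ and the system.

Reveal $J$ one position at a time. Suppose that $k$ of the positions before $i$ lie in $J$, and that $i\in J$ with conditional probability $p$. The state of these $k$ factors together with the $i$-th is $\varrho_{k+1}$ or $\varrho_k\otimes\sigma$, according as $i\in J$ or not. By the chain rule and Pinsker's inequality, position $i$ contributes at least $\frac12\E\,p(1-p)\theta_k^2$ to $I$. For $n/L^2\leq2n-i<2n/L^2$ we have $k\geq k_0=n-2n/L^2$ and $\E\,p(1-p)\geq1/8$. Hence $\theta_{k_0}\ll L^{-4}$.

The Alicki--Fannes inequality now gives $\Ent(\varrho_{k+1})-\Ent(\varrho_k)\geq\Ent(\sigma)-o(1)$ for $k\leq k_0$. Each remaining increment is at least $-L$.
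\end{proof}

We shall cut $\rho$ into pieces by the following construction. Let $\tau$ be a real $\delta$-representation on $A^r$, on a space $V$ with $1\leq\dim V\leq D$. Assume that $R^{1/3}\leq r\leq R$ and $\exp(-L^9)\leq\delta\leq\exp(-L^8)$. Put $\chi=\tr\tau$, $s=r/d^5$ and $r'=r\exp(-L^{10})$. Let $w$ be the probability measure on $A^{r/4}$ proportional to $\exp(-|g|_A/s)$, where $|g|_A$ is word length. For an even integer $n\in[u,d^2]$ define
\[T=\sum_gw(g)\tau(g)^{\otimes n},\qquad y^n=\|T\|_2^2,\qquad\varrho=y^{-n}TT^*.\]
Here $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Since $V^{\otimes n}$ contains an orthogonally invariant vector, $y\geq1$. Let $\sigma$ be the marginal of $\varrho$ on one factor.

\begin{lemma}\label{cut} In this situation the following hold.
\begin{enumerate}
\item[(i)] If $|\chi|\geq x$ on $e^{-c}|A|$ elements of $A^s$, then $y^n\gg e^{-c-2u}x^n$.
\item[(ii)] $\|(\tau(g)^{\otimes n}-1)T\|_2^2\leq d^{O(1)}\delta y^n$ for $g\in A$, and $\|y\sigma\|\leq1+o(1)$.
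\item[(iii)] Let $E$ be the spectral subspace of $y\sigma$ above a suitable point of $[1/20,1/10]$. On $A^{r'}$ the map $\tau$ is within $d^{O(1)}\delta$ of a sum $\tau_E\oplus\tau'$ of $d^{O(1)}\delta$-representations on $E$ and $E^\perp$. Moreover $\tau_E(A^{r'})$ is covered by $\exp(nL^3)$ sets of diameter $1/100$.
\end{enumerate}
\end{lemma}

\begin{proof} The measure $\nu=w*w$ is $O(1/|A|)$ everywhere, and is $\gg e^{-2u}/|A|$ on $A^s$. Translation on either side by an element of $A^{r'}$ multiplies it by $1+O(\delta)$. There is also an error of total mass at most $e^{-d^4}$, which is negligible because $|\chi|^n\leq e^{d^3}$.

Up to $O(d\delta)$, the trace of a product of boundedly many values of $\tau$ is the value of $\chi$ at the product. Since $n$ is even and $y\geq1$, Minkowski's inequality shows that $\sum\nu\chi^n$ and $\langle\tau(g)^{\otimes n}T,T\rangle$ both equal $y^n(1+O(d^{O(1)}\delta))$. This gives (i) and the first part of (ii). In the same way,
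\[y\sigma=\sum_gf(g)\tau(g)+O(d^{O(1)}\delta),\qquad f=y^{1-n}\nu\chi^{n-1}.\]
H\"older's inequality gives $\|f\|_1\leq1+o(1)$, which completes (ii).

The last formula also shows that $y\sigma$ commutes with $\tau(A^{r'})$ up to $d^{O(1)}\delta$. Cut its spectrum in a gap of length $\gg1/d$, and take the polar parts of the two diagonal blocks of $\tau$. This gives $\tau_E$ and $\tau'$.

If $E\neq0$ then $\|f\|_1\gg1$. Sample $m=O(L)$ elements from $|f|/\|f\|_1$. With probability $0.9$, the corresponding signed and rescaled mean of $\tau$ is within $10^{-5}$ of $y\sigma$. Let $\mathcal G$ be the set of such samples having the most likely pattern of signs. If $g\mathcal G$ meets $g_0\mathcal G$, then $\|(\tau(g)-\tau(g_0))y\sigma\|\leq3\cdot10^{-5}$. Since $|f|\leq e^{O(nL)}/|A|$, Lemma \ref{sample} gives the covering.
\end{proof}

Suppose that, starting from $\rho$ on $A^{\sqrt R}$ or $A^R$ and passing repeatedly from $\tau$ to $\tau'$, we exhaust the space in $O(L)$ steps. The errors and radii then stay in the permitted ranges. As $\rho$ is separated, we get $|A|\leq\exp(O(nL^4))$. For $n\leq uL^{22}$ this contradicts \eqref{scale}. Both of the next two proofs end in this way.

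\begin{lemma}\label{many} We have $|\Omega|\geq e^{-b}|A|$, where $b=uL^{21}$.
\end{lemma}

\begin{proof} Suppose not, and start from $r=\sqrt R$ with $n=uL^{15}$. Let $x$ be the maximum of $|\chi|$ on $A^{r'}\setminus\Omega$, and let $x'$ be the corresponding quantity for $\tau'$. It suffices to prove that $x\geq1/2$ and $x'\leq x/2$.

For $k\in\{n,2n\}$ let $B_k=\E_{g\in A}\tau(g)^{\otimes k}$. Then
\[1\leq\|B_k\|_2^2\leq(x+O(d\delta))^k+e^{-b}d^k.\]
So $x\geq1/2$, and $B_k$ has $O(x^k)$ singular values exceeding $1/2$. Their span is invariant under permutations. By Lemma \ref{cut}(ii), it carries all but $d^{O(1)}\sqrt\delta$ of the mass of $\varrho$ when $k=n$, and of $\bar\varrho$ when $k=2n$. Therefore
\[\Ent(\varrho)\leq n\log x+O(1),\qquad\Ent(\bar\varrho)\leq2n\log x+O(1).\]
On the other hand, an element of $A^{r'}\setminus\Omega$ has at least $e^{-a}|A|$ conjugates by $A$. By Lemma \ref{cut}(i) and $\|T\|\leq1$,
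\[\Ent(\varrho)\geq n\log y\geq n\log x-2a.\]
Lemma \ref{shuffle} now gives $\Ent(\sigma)\leq\log x+o(1)\leq\log y+o(1)$. As $\|y\sigma\|\leq1+o(1)$, all but $o(1)$ of the trace of $\sigma$ lies on $E$. Thus $m=\dim E$ is at least $0.9x$.

Let $B=A^{r''+3}$, where $r''=r'\exp(-L^{10})$. Divide $B$ into at most $e^c$ cells, $c=nL^3$, on each of which $\tau_E$ has diameter at most $1/100$. Write $g\sim h$ when $g$ and $h$ lie in the same cell. Every power of the kernel $K(g,h)=\tr(\tau'(g)\tau'(h)^*)$ is positive semidefinite. By Cauchy--Schwarz,
\[\sum_{g\sim h}K^j\geq e^{-c}\sum_{g,h\in B}K^j\geq0.\]
For even $j$ the middle sum is at least $e^{-a}|A|^2(x'-o(1))_+^j$, as one sees from the conjugates of an element attaining $x'$. With $k=uL^{19}$ even, the binomial theorem gives
\[\sum_{g\sim h}(K+m)^k\geq\tfrac12e^{-c-a}|A|^2(x'+m-o(1))^k.\]
But if $g\sim h$ and $gh^{-1}\notin\Omega$, then $|K+m|\leq x+m/100+o(1)$. The other pairs contribute at most $e^{u-b}|A|^2d^k$, which is negligible. Taking $k$-th roots, we obtain $x'+m\leq(1+o(1))(x+m/100)$. Hence $x'\leq x/2$.
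\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(ii)] Suppose that any $L^6$ elements of $\Omega$ generate a tame group. Start from $r=R$ with $n=uL^{22}$. We show that $\dim E\geq\frac15\dim V$ at each step. The idea, as in the Alon--Roichman theorem \cite{ar}, is that a few random elements detect all invariant tensors of low degree.

Complexify $V$ and let $j=L^4$. Let $\pi(g)$ denote conjugation by $\tau(g)^{\otimes j}$ on operators on $V^{\otimes j}$. By matrix concentration there are $g_1,\dots,g_{L^6}\in\Omega$ for which the mean of $\pi(g_i)$ is within $10^{-3}$ of $\E_{g\in\Omega}\pi(g)$. By Proposition \ref{improve}, the $\tau(g_i)$ are within $\exp(-L^8/2)$ of a finite group $F$. Let $v$ and $\Lambda$ be given by Lemma \ref{orbits}.

Let $\varsigma_v$ be the average over $F$ of the projection onto $v^{\otimes j}$. Let $\Pi_v$ be the projection onto its range, which has rank at most $\Lambda$. The unit vector $\varsigma_v^{1/2}$ is fixed by $F$, so $\E_{g\in\Omega}\langle\pi(g)\varsigma_v^{1/2},\varsigma_v^{1/2}\rangle\geq0.998$. By Cauchy--Schwarz, $\E_{g\in\Omega}\tr(\Pi_v\,\pi(g)\varsigma_v)\geq0.99$. So with probability at least $0.98$ over $g$ and $v$, the vector $\tau(g)v$ lies in
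\[Q_v=\{z:\|z\|=1,\ \|\Pi_vz^{\otimes j}\|^2\geq1/2\}.\]
Tensor powers of vectors spanning well separated lines have inner products at most $e^{-cj}=o(1/\Lambda)$. By Bessel's inequality, $Q_v$ is therefore covered by $O(\Lambda)$ sets of diameter $1/10$.

Now sample $k=O(DL)$ vectors $v_i$. We can arrange that the mean of $v_iv_i^*$ is within one percent of $1/\dim V$. We can also arrange that, for half of all $g\in\Omega$, we have $\tau(g)v_i\in Q_{v_i}$ for at least $0.9k$ indices. Classify these $g$ by this set of indices and by the small sets containing the vectors $\tau(g)v_i$. By Lemma \ref{many}, some class has at least $e^{-2b}|A|$ elements. If $g$ and $h$ lie in it, then $\chi(h^{-1}g)\geq\frac12\dim V$.

Lemma \ref{cut}(i) gives $\tr(y\sigma)=y\geq\frac13\dim V$. Since $\|y\sigma\|\leq1+o(1)$, it follows that $\dim E\geq\frac15\dim V$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{babai} and Corollary \ref{margulis}}\label{end}

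\begin{proof}[Proof of Theorem \ref{babai}] Let $|G|\leq e^d$ and $\eps=L^{-6}/2$. Let $\Delta\geq1$ bound the diameters of all nonabelian simple groups of order at most $|G|^{1-\eps}$. We show that $\diam(G)\leq\Delta\exp(L^{46})$. Applying this $O(L^7)$ times proves the theorem.

If the inequality fails for a generating set $S$, then $G$ is $\Delta\exp(L^{45})$-rigid, because a long geodesic carries many disjoint balls. By Corollary \ref{faithful} and Proposition \ref{improve}, any subgroup of order at most $|G|^{1-\eps}$ generated by elements of $S^{n_0}$ is tame. Proposition \ref{key}(i) thus shows that $|C_G(g)|>|G|^{1-\eps}$ for every $g\in\Omega$. The subgroup $H$ of Proposition \ref{key}(ii) then has $|C_G(H)|\geq|G|^{1/2}$. By fact (6), $|H|\leq|G|^{1/2}$. So $H$ is tame, a contradiction.
\end{proof}

\begin{proposition}\label{norigid} No group is $\exp(L^{64})$-rigid.
\end{proposition}

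\begin{proof} Suppose otherwise. Among all $n$-rigid groups $G=\langle S\rangle$, with any $n\geq1$, choose one for which
\[\log\log|S^n|-L^{-62}\log n\]
is within $L^{-8}$ of its infimum. Then $n\geq\exp(L^{63})$. Put $h=\log|S^n|$, $n'=n\exp(-L^{55})$ and $\eps=2L^{-7}$. By our choice, the ball of radius $n'$ in any $n'$-rigid group has at least $e^{(1-\eps)h}$ elements.

We claim that if $Y\subseteq S^{n_0}$, then $H=\langle Y\rangle$ is tame or has a $2n'$-rigid quotient. Let $N$ be maximal among the tame normal subgroups of $H$ generated by subsets of $Y^{3n'}$. Suppose that $H/N$ is nontrivial and not $2n'$-rigid. By Lemma \ref{chain} there is a normal subgroup $N_1>N$, generated by a subset of $Y^{3n'}$, with $|\gamma_{d^2}(N_1/N)|\leq e^{2d}$.

Modulo the soluble radical of $N$, the group $N_1$ has a normal subgroup of order at most $\exp(2d^3)$ with quotient nilpotent of class at most $d^2$. The centralizer of this finite subgroup has derived length $O(L)$ and index at most $\exp(d^7)$. By Theorem \ref{babai}, $N_1$ is $\exp(L^{54})$-tame. Corollary \ref{faithful} for $G$, with $W=L^{10}$, and Proposition \ref{improve} now show that $N_1$ is tame. This contradicts the maximality of $N$ and proves the claim.

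Let $B=S^{n/10}$. By the claim and Proposition \ref{key}(i), $|C_G(g)\cap B|\geq e^{(1-\eps)h}$ for each $g\in\Omega$. So $g$ has at most $e^{\eps h}$ conjugates by $B$. For the subgroup $H=\langle Y\rangle$ of Proposition \ref{key}(ii), the pigeonhole principle gives
\[|C_G(H)\cap B^2|\geq|B|e^{-L^6\eps h}\geq e^{2h/3}.\]
But $H$ also has a $2n'$-rigid quotient, in which all central elements of $Y^{2n'}$ become trivial. Hence $B$ meets at least $e^{(1-\eps)h}$ cosets of $C_G(H)$. This gives $|B^3|>e^h$, which is absurd.
\end{proof}

Two more lemmas will remove the bound on the size of the ball. The first replaces $S$ by a dense set, at a cost which is a small power of the radius obtained.

\begin{lemma}\label{thicken} Let $A$ be a $K$-approximate group with $K$ large, and let $S^R\subseteq A$ with $R\geq(\log K)^C$. There are $d\leq(\log K)^{O(1)}$ and a set $S'$ with $S\subseteq S'\subseteq\langle A\rangle$, such that $|A|\leq e^d|S'|$ and $|S'^n|\leq e^d|S'|$ for $n=d^{C_0}$.
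\end{lemma}

\begin{proof} Put $p=\log K$. Let $\nu$ be the normalized tent of scale $R/3p$ around $A$, and let $F=\nu*1_{A^3}$. Then $F=1$ on $A$, and $F$ is supported on $A^5$. The length function $|g|=|A|^{-1/p}\|gF-F\|_p$ is $O(p/R)$ on $S$, and its open unit ball lies in $A^6$. By the Marcinkiewicz--Zygmund inequality, with probability at least $1/2$ the mean of $O(p/r^2)$ random translates of $1_{A^3}$ is within $r/2$ of $F$ in this norm. By Lemma \ref{sample}, the ball of radius $r$ has at least $\exp(-O(p^2/r^2))|A|$ elements.

Let $k=10C_0$, $r_0=1/2$ and $r_{j+1}=(r_j/p)^4$. Let $d=(p/r_{k+1})^3$. For $j\leq k$ the pigeonhole principle gives a ball $U_j$ of radius between $r_j/2$ and $3r_j/4$, whose enlargement $U_j^+$ by $r_{j+1}$ has at most twice its size. If $C$ is large we may also require that $|SU_k|\leq(1+1/2n)|U_k|$. Let $u_j$ be the uniform measure on $U_j$, and put
\[\psi=u_k*\dots*u_0,\qquad S'=\{g:\|g\psi-\psi\|_1\leq1/n\}.\]
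Then $S\subseteq S'$ and $S'^n\subseteq A^{12}$.

Give functions on $U_j^+$ the norm $|U_j^+|^{1/2}\|\cdot\|_2$, which dominates $\|\cdot\|_1$. Right convolution by $u_{j-1}$ maps them to functions on $U_{j-1}^+$, with Hilbert--Schmidt norm at most $\sqrt2$. The composite of these $k$ maps has $i$-th singular value $O(i^{-k/2})$. The functions $g\psi$ with $|g|\leq r_{k+1}$ lie in the image of a bounded set. They are therefore covered by $\exp(O(n^{2/k}\log n))$ sets of $\ell^1$ diameter $1/n$. Thus $|S'|\geq e^{-d/2}|A|$.
\end{proof}

The second lemma is a local form of the argument of Milnor and Wolf.

\begin{lemma}\label{wolf} Suppose that $G=\langle S\rangle$ is not virtually nilpotent, but that all its proper quotients are. If $|S^n|\leq e^d|S|$ and $n\geq d^{10}$, then no nontrivial element of $S^{\sqrt n}$ lies in a finite-by-nilpotent normal subgroup.
\end{lemma}

\begin{proof} The group $G$ has no nontrivial finite normal subgroup. So a counterexample gives a nilpotent $N\neq1$ which is the normal closure of $S^{\sqrt n}\cap N$. Counting cosets gives $|S^{n-1}\cap N|\leq e^d|S^2\cap N|$. By Lemma \ref{chain}, $X=S^{2\sqrt n}\cap N$ generates $N$. By P.~Hall's criterion, $G/[N,N]$ is not virtually nilpotent. Hence $N\cong\Z^k$.

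Choose $k$ elements of $X$ with largest determinant. The translates of $X$ by three times their subset sums are disjoint, and it follows that $k\leq2d$.

A normal subgroup of finite index in $G$ acts triangularly on $\C^k$. As $G$ is not virtually nilpotent, one of the diagonal characters has infinite image. Consider its weight space in an irreducible $G$-subquotient. The stabilizer of this space has index at most $k$, so it is generated by elements of $S^{2k}$, and its determinant on the space has infinite image. Thus some $g\in S^{2k}$ has an eigenvalue which is not a root of unity. By Dimitrov's theorem \cite{dimitrov}, some Galois conjugate of this eigenvalue has modulus at least $2^{1/4k}$.

So $T=g^{8k}$ multiplies some nonzero linear form $\lambda$ by a number of modulus at least $4$. Let $x\in X$ maximize $|\lambda|$. The $2^{2d}$ sets $X+\sum_{i=1}^{2d}e_iT^ix$, $e_i\in\{0,1\}$, are disjoint and lie in $S^{n-1}\cap N$. This is a contradiction.
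\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] We may assume that $K$ is large. Suppose that $\langle S\rangle$ is not virtually nilpotent. Finitely generated virtually nilpotent groups are finitely presented, so $\langle S\rangle$ has a quotient $G$ as in Lemma \ref{wolf}. Replace $A$ by the image of $A^2\cap\langle S\rangle$, which is a $K^3$-approximate group \cite[Lemma 2.2]{dim}. We may thus suppose that $\langle S\rangle=\langle A\rangle=G$.

Apply Lemma \ref{thicken}, and then Proposition \ref{rep} to $S'$ with $h=d$. By the pigeonhole principle in $O(D)$, the set
\[X=\{g\in S'^2:\|\rho(g)-1\|\leq d^{-13}\}\]
has at least $\exp(-d^{O(1)})|S'|$ elements. By Lemma \ref{chain}, its normal closure is generated by its conjugates by words of length $d^{O(1)}$. Since $C_0$ is large, Proposition \ref{rep}(ii) shows that this normal closure is finite-by-nilpotent. By Lemma \ref{wolf}, $X=\{1\}$.

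It follows that $|S^R|\leq|A|\leq e^{d'}$ for some $d'=(\log K)^{O(1)}$. Apply Lemma \ref{wolf} once more, this time to $S$. It shows that $G$ is $\sqrt R$-rigid with respect to the parameter $d'$. Proposition \ref{norigid} gives $\log R\ll(\log\log K)^{64}$, which is false if $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{margulis}] We argue as in \cite{bgt}. Let $A$ be the set of elements moving $x$ by at most $2$. Two elements sending $x$ into the same ball of radius $1$ differ on the right by an element of $A$. So $A$ is a $K$-approximate group. The elements moving $x$ by at most $2/R$ form a set $S$ with $S^R\subseteq A$, and Theorem \ref{main} applies. In the Riemannian case the Bishop--Gromov inequality gives $K=e^{O(n)}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ar} N. Alon and Y. Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms 5 (1994).
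\bibitem{bel} M. Belolipetsky, \emph{Hyperbolic orbifolds of small volume}, Proc. ICM 2014.
\bibitem{bdky} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015).
\bibitem{bgt} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).
\bibitem{dim} E. Breuillard, B. Green and T. Tao, \emph{A nilpotent Freiman dimension lemma}, European J. Combin. 34 (2013).
\bibitem{cd} A. Chermak and A. Delgado, \emph{A measuring argument for finite groups}, Proc. Amer. Math. Soc. 107 (1989).
\bibitem{cs} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010).
\bibitem{dimitrov} V. Dimitrov, \emph{A proof of the Schinzel--Zassenhaus conjecture on polynomials}, arXiv:1912.12545.
\bibitem{dona} D. Dona, \emph{The diameter of products of finite simple groups}, arXiv:1902.06932.
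\bibitem{emst} S. Eberhard, E. Maini, L. Sabatini and G. Tracey, \emph{Diameter bounds for arbitrary finite groups and applications}, arXiv:2604.15303.
\bibitem{glasby} S. P. Glasby, \emph{The composition and derived lengths of a soluble group}, J. Algebra 120 (1989).
\bibitem{gleason} A. Gleason, \emph{Groups without small subgroups}, Ann. of Math. 56 (1952).
\bibitem{gkr} K. Grove, H. Karcher and E. Ruh, \emph{Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems}, Math. Ann. 211 (1974).
\bibitem{hmpq} Z. Halasi, A. Mar\'oti, L. Pyber and Y. Qiao, \emph{An improved diameter bound for finite simple groups of Lie type}, arXiv:1812.04566.
\bibitem{hs} H. Helfgott and \'A. Seress, \emph{On the diameter of permutation groups}, Ann. of Math. 179 (2014).
\bibitem{kw} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
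\bibitem{kazhdan} D. Kazhdan, \emph{On $\eps$-representations}, Israel J. Math. 43 (1982).
\bibitem{ls} V. Landazuri and G. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).
\bibitem{ozawa} N. Ozawa, \emph{A functional analysis proof of Gromov's polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem{st} Y. Shalom and T. Tao, \emph{A finitary version of Gromov's polynomial growth theorem}, Geom. Funct. Anal. 20 (2010).
\bibitem{tointon} M. Tointon, \emph{Approximate subgroups of residually nilpotent groups}, arXiv:1509.03876.
\bibitem{tropp} J. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).
\bibitem{wilde} M. Wilde, \emph{Quantum Information Theory}, 2nd ed., Cambridge Univ. Press, 2017.
\bibitem{quant} \emph{The quantitative structure of approximate groups}, arXiv:2612.19666.
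\bibitem{convex} \emph{Convex models and quantitative structures of approximate groups}, arXiv:2612.50744.
\end{thebibliography}

\end{document}
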